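\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,mathtools,mathrsfs,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Curvature estimates and wind waves]{Two-phase curvature estimates and an application to self-touching water waves in the presence of wind}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the curvature of a capillary interface between two steady rotational flows without using a chord-arc condition. We apply the bound to periodic capillary-gravity waves on water of finite depth beneath a sheared wind, for which Le constructed small waves at large surface tension. For every positive surface tension and every stagnation-free wind with H\"older vorticity, as well as for a class of winds with critical layers, we obtain continua that lead from a laminar flow through overhanging waves to a wave that touches itself. Speed, length, curvature and velocity stay bounded along each continuum.
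\end{abstract}
\maketitle

\section{Introduction}

\subsection{Elliptic theory}
Write $z=x+iy$, and let $D_r(z_0)$ be the open disc of radius $r$ about $z_0$. Let $\Gamma$ be an embedded $C^2$ curve in the plane that tends to infinity at both ends. It has a region $\Omega_1$ on its left and a region $\Omega_2$ on its right. Its curvature $\kappa$ is positive where it bends towards $\Omega_1$. Near a point $z_0\in\Gamma$ we study the transmission problem
\begin{equation}\label{local}
\begin{dcases}
|\Delta\psi_i|\le\Lambda &\text{in }\Omega_i\cap D_r(z_0),\\
\psi_i=0 &\text{on }\Gamma\cap D_r(z_0),\\
\sigma\kappa=\tfrac12q_2^2-\tfrac12q_1^2+b&\text{on }\Gamma\cap D_r(z_0).
\end{dcases}
\end{equation}
Here $q_i:=|\nabla\psi_i|$ on $\Gamma$, and $b:=Gy-B$ with constants $G$ and $B$. Each $\psi_i$ is $C^2$ up to $\Gamma$ and is extended by zero across it.

\begin{thm}[Interface estimate]\label{thm:est}
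Given $\sigma,r,\varepsilon,G,\Lambda>0$, there is a constant $C$ with the following property. Suppose that \eqref{local} holds, that $\{i,j\}=\{1,2\}$, and that for some $K\ge1$
\[
|\psi_i|\le\Lambda,\qquad|\psi_j|\le\Lambda\sqrt K,\qquad|b|\le K\qquad\text{in }D_r(z_0).
\]
Then $q_i(z_0)^2\le\varepsilon K+C$.
\end{thm}

In particular, bounds on $\psi_1$, $\psi_2$ and $b$ control the curvature, however closely $\Gamma$ approaches itself. The estimate is critical: connectedness of $\Gamma$ only gives $|\psi_i|\le C\dist(\cdot,\Gamma)^{1/2}$, and $1/2$ is the scaling exponent of the interface condition.

\subsection{Wind-driven capillary-gravity waves}
Now let $\Gamma$ be $2\pi$-periodic and symmetric about $x=0$. Air occupies the region $\Omega_1$ between $\Gamma$ and the lid $y=\ell$, and water occupies the region $\Omega_2$ between $\Gamma$ and a flat bed. The surface tension is $\sigma>0$, and $G:=g(\varrho_2-\varrho_1)>0$, where $\varrho_i$ are the densities. The factors $\sqrt{\varrho_i}$ are absorbed into the stream functions.

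As is usual for overhanging waves \cite{CV,WW}, we prescribe conformal depths $\ell,d>0$. That is, there are conformal maps
\[
Z_1:\{0<\Im\zeta<\ell\}\to\Omega_1,\qquad Z_2:\{-d<\Im\zeta<0\}\to\Omega_2
\]
that take $\R$ to $\Gamma$ and commute with $\zeta\mapsto\zeta+2\pi$ and $\zeta\mapsto-\bar\zeta$. For a flat interface these are the actual depths.

A \emph{wind} consists of a bounded vorticity function $\gamma$ on $\R$ and a solution of $\Psi''=\gamma(\Psi)$, $\Psi(0)=0$. We put $U:=\Psi'$ and $U_0:=U(0)$, fix $\alpha\in(0,1)$, and assume one of the following:
\begin{enumerate}[label=(W\arabic*)]
\item $\gamma\in C^{0,\alpha}(\R)$ and $\inf U>0$;
\item $\gamma\in C^1(\R)$ and $\inf\gamma'>-\pi^2/\ell^2$.
\end{enumerate}
Every laminar air flow considered by Le \cite{Le} falls under (W1): its direction is immaterial, and its profile extends from $[0,\ell]$ to a positive $C^{1,\alpha}$ function that is constant near infinity. Condition (W2) allows critical layers and includes every constant vorticity.

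For $\lambda\ge-1$ put $\lambda_+:=\max(\lambda,0)$ and $\mu:=\min(1,1+\lambda)$. A \emph{wave} is a periodic, symmetric $C^{2,\alpha}$ solution, for some constant $B$, of
\begin{equation}\label{wave}
\begin{dcases}
\Delta\psi=\gamma(\psi)\ \text{ in }\Omega_1,&\psi=\Psi(\ell)\ \text{ on the lid},\\
\Delta\psi_2=0\ \text{ in }\Omega_2,&\psi_2=-\lambda_+d\ \text{ on the bed},\\
\psi=\psi_2=0\ \text{ on }\Gamma,&\sigma\kappa=\tfrac12q_2^2-\tfrac12q_1^2+Gy-B\ \text{ on }\Gamma,
\end{dcases}
\end{equation}
where $\psi_1:=\mu\psi$. For $\lambda\ge0$ this is the air-water system of \cite{Le} with the given wind, and $\lambda$ is the wave speed relative to the water. For $\lambda<0$ the water is at rest relative to the wave and the wind is reduced by the factor $\mu$. The flat solutions are called \emph{laminar}.

The dispersion function is
\begin{equation}\label{disp}
\mathcal D_n(\lambda):=\sigma n^2+G-\mu^2\mathcal A_n-\lambda_+^2\,n\coth nd,\qquad n\ge1,
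\end{equation}
where $\mathcal A_n$, given in \eqref{An}, depends only on the wind and $\ell$. It is positive at $-1$, monotone on $[-1,0]$, and strictly decreasing to $-\infty$ on $[0,\infty)$. Hence it has exactly one zero $\lambda_n$, at which it changes sign. Let $\Sigma_n$ be the closure of the set of non-laminar $2\pi/n$-periodic waves, in the topology of Section \ref{sec:form}.

We say that a sequence of waves \emph{converges to a self-touching wave} if:
\begin{itemize}
\item curvature, length per period and velocity are uniformly bounded;
\item $\lambda$, $B$ and the level of the bed converge, and $\psi,\psi_2$ converge uniformly;
\item the interfaces, parametrized proportionally to arclength, converge in $C^1$ to a curve that is not injective.
\end{itemize}
The limit curve is regular and $C^{1,1}$, and its self-contacts are tangential. By Schauder theory, the limit solves \eqref{wave} classically away from the contact points.

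\begin{thm}[Existence of self-touching wind waves]\label{thm:main}
Fix $\sigma,G,d,\ell>0$ and a wind satisfying \textup{(W1)} or \textup{(W2)}. For every $n\ge1$, the laminar flow at $\lambda_n$ belongs to $\Sigma_n$. Its connected component $\mathcal C_n$ in $\Sigma_n$ has the following properties.
\begin{enumerate}[label=\alph*)]
\item Suppose that \textup{(W1)} holds, $\lambda_n>0$, and $\lambda_{jn}\ne\lambda_n$ for $j\ge2$. Then $\mathcal C_n$ is a real-analytic curve near the bifurcation point.
\item On $\mathcal C_n$ we have $\lambda\le C\sqrt n$. Curvature, length and velocity are bounded on $\mathcal C_n$, and the interfaces stay a fixed distance from the bed and the lid.
\item Some sequence in $\mathcal C_n$ converges to a self-touching wave. In particular, $\mathcal C_n$ contains overhanging waves.
\item There are $\sigma_0$, depending only on the wind and the depths, and $n_0$, depending also on $\sigma$ and $G$, such that $\lambda>0$ throughout $\mathcal C_n$ whenever $\sigma\ge\sigma_0$ or $n\ge n_0$.
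\end{enumerate}
\end{thm}

Thus, for every $\sigma>0$, continua of waves under exactly the prescribed wind reach self-contact. In the regime of large $\sigma$ treated in \cite{Le}, all the continua do so, including that of the fundamental mode. Since $\sigma_0$ does not depend on $G$, scaling the interface condition gives the same conclusion for arbitrary $\sigma$ and any sufficiently small multiple of a given wind.

One would like to dispense with the range $\lambda<0$ whenever $\lambda_n>0$. This cannot be done.

\begin{thm}[Sharpness]\label{thm:sharp}
For all $\sigma,d,\ell>0$ there are $G>0$ and a uniform wind such that $\lambda_1>0$, and the component of $\mathcal C_1\cap\{\lambda\ge0\}$ through the bifurcation point is compact and consists of graphs.
\end{thm}

At fixed wind, therefore, a continuum either reaches self-contact or slows down to $\lambda=0$, and both cases occur. We do not claim that $\mathcal C_n$ is globally a curve, or that the minimal period is constant along it.

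\subsection{History of the problem}
Walsh, B\"uhler and Shatah \cite{WBS} constructed small steady gravity waves under a sheared wind. Le \cite{Le} added surface tension. His main theorem gives a local $C^1$ curve of waves without stagnation when $\sigma$ is large. He fixes the fluxes and the mean thickness of the air instead of the conformal depths; see Remark \ref{rem:Le}. Small interfacial waves with constant vorticities and a critical layer were found by Matioc \cite{Mat}.

The closest global results are those of Ambrose, Strauss and Wright \cite{ASW}, for two irrotational fluids of infinite depth, and of Wahl\'en and Weber \cite{WW}, for one fluid with general vorticity. In both, self-intersection is one of several alternatives. The list in \cite{ASW} also contains unbounded length, unbounded curvature, unbounded vortex sheet strength and return to a flat state, and in one case unbounded speed. Computations illustrating it appear in \cite{AAPW}. Global branches for two layers of constant vorticity in a channel were obtained by Doak, Matthies, Sewell and Wheeler \cite{DMSW}, who also use one conformal map for each layer. Overhanging and self-touching capillary-gravity waves have been constructed by perturbing Crapper's explicit solutions \cite{Cra}, with small gravity and small upper density \cite{AAW,CEG1,CEG2}. Theorem \ref{thm:main} treats two fluids and general wind shear, needs no such smallness, and has a single outcome.

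\subsection{Plan of the article}
Section \ref{sec:ell} proves Theorem \ref{thm:est} by blow-up. The formula of Caffarelli, Jerison and Kenig \cite{CJK} removes one phase, and Bonnet's monotonicity argument \cite{Bon} shows that the other looks like a crack tip from far away. We then show that surface tension cannot hold such a crack closed.

Section \ref{sec:waves} treats the waves. As in \cite{ASW,WW}, inverting the curvature gives a compact fixed point problem, and Theorem \ref{thm:est} controls its solutions at bounded speed. To bound the speed, we show that every fast non-laminar wave has a winding number comparable to $\lambda^2$. Finally, passing to a smaller period, a familiar device in equivariant bifurcation theory, rules out compact continua. Two quoted theorems are stated in the Appendix. The classical results of Beurling, Koebe and Kellogg--Warschawski can be found in \cite{GM,Pom}.

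\section{Elliptic theory}\label{sec:ell}

Put $\kappa_2:=\kappa$ and $\kappa_1:=-\kappa$, so that $\kappa_i>0$ where $\Gamma$ bends away from $\Omega_i$. The interface condition reads
\begin{equation}\label{kappai}
\sigma\kappa_i=\tfrac12q_i^2-\tfrac12q_j^2+(-1)^ib.
\end{equation}
With $ds$ denoting arclength on $\Gamma$, we have, as measures,
\begin{equation}\label{kato}
\Delta|\psi_i|\ge q_i\,ds-\Lambda,\qquad|\Delta\psi_i|\le q_i\,ds+\Lambda.
\end{equation}
We will also use a consequence of the theorem of turning tangents. If a simple arc crosses a bounded convex region from boundary to boundary, then along that arc
\begin{equation}\label{turn}
\Big|\int\kappa\,ds\Big|\le2\pi.
\end{equation}
Indeed, close it up along the boundary. The boundary arc turns by an angle in $[0,2\pi]$, and the two exterior angles lie in $[0,\pi]$.

\subsection{Growth and gradient bounds}
In this subsection the constants are absolute, and $D_s=D_s(z_0)$.

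\begin{lemma}[growth]\label{lem:beur}
Let $w\ge0$ be continuous in $D_r$, vanish on $\Gamma$, and satisfy $\Delta w\ge-\Lambda$. Then
\[
\sup_{D_s}w\le C(s/r)^{1/2}\Big(\sup_{D_r}w+\Lambda r^2\Big),\qquad0<s\le r.
\]
\end{lemma}
\begin{proof}
Let $\omega$ be harmonic measure in $D_r\setminus\Gamma$ with pole in $D_s$. Beurling's projection theorem gives $\omega(|z-z_0|\ge\rho)\le C(s/\rho)^{1/2}$ for $\rho\le r$. Hence $\int|z-z_0|^2d\omega\le Cs^{1/2}r^{3/2}$. Now integrate the subharmonic function $w+\Lambda|z-z_0|^2/4$ against $\omega$.
\end{proof}

The next lemma needs only a one-sided curvature bound and does not use the interface condition. Its geometric step is a version of the argument of Pestov and Ionin \cite{PI}.

\begin{lemma}[barrier]\label{lem:bar}
Suppose that $\kappa_i\le1/(2r)$ on $\Gamma\cap D_r$. Then
\[
|\nabla\psi_i(z)|\le C\Big(r^{-1}\sup_{D_r}|\psi_i|+\Lambda r\Big)
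\]
for $z=z_0$, and for each $z\in\Omega_i\cap D_{r/2}$ that has $z_0$ as a nearest point on $\Gamma$.
\end{lemma}
\begin{proof}
The arc $\beta$ of $\Gamma\cap D_r$ through $z_0$ cuts $D_r$ into Jordan domains $D^\pm$, with $D^+$ on the side of $\beta$ facing $\Omega_i$. For $z\in\beta$, let $E(z)$ be the largest open disc in $D^-$ tangent to $\beta$ at $z$. Its radius is at most $r$. By the curvature bound there is $s_0>0$ such that a closed disc of radius at most $r$, tangent at $z$ on this side, contains no other point of $\beta$ within arclength $s_0$ of $z$. By maximality, $E(z)$ touches $\partial D^-$ at a second point.

Suppose that $E(z_0)$ has radius less than $r/2$. Then $\beta$ has a subarc whose two ends are touched by one disc in $D^-$. Let $z$ be its midpoint. Contact points of distinct discs in a Jordan domain cannot interlace, so $E(z)$ has a second contact point in the same subarc. This gives a subarc of the same kind and at most half the length. Iterating contradicts the choice of $s_0$.

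Hence $D^+$ avoids the tangent disc of radius $r/4$ at $z_0$. Call its centre $z_1$. For a suitable $C$, the maximum principle in $D^+$ gives
\[
|\psi_i(z)|\le C\Big(\sup_{D_r}|\psi_i|+\Lambda r^2\Big)\log\frac{4|z-z_1|}r-\frac\Lambda4\Big(|z-z_1|^2-\frac{r^2}{16}\Big).
\]
This proves the claim at $z_0$. For the other points, apply the interior gradient estimate in $D_{|z-z_0|}(z)\subset D^+$.
\end{proof}

We use the following selection twice. Let $z_*$ maximize $(r/2-|z-z_0|)q_i(z)^2$ on $\Gamma\cap\overline{D_{r/2}}$, and put $\rho:=r/2-|z_*-z_0|$ and $M:=q_i(z_*)^2$. If $q_i(z_0)\neq0$, then
\begin{equation}\label{select}
\rho M\ge\tfrac r2\,q_i(z_0)^2,\qquad q_i^2\le2M\ \text{ on }\Gamma\cap D_{\rho/2}(z_*).
\end{equation}

\begin{lemma}[small data]\label{lem:small}
There is $e_0>0$ with the following property. If \eqref{local} holds, $|b|\le K$ on $\Gamma\cap D_r$, and
\[
e:=r^{-1}\Big(\sup_{D_r}|\psi_i|+\Lambda r^2\Big)^2\le e_0\sigma,
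\]
then $q_i(z_0)^2\le Ce(1/r+K/\sigma)$.
\end{lemma}
\begin{proof}
By \eqref{kappai} and \eqref{select}, $\sigma\kappa_i\le M+K$ in $D_{\rho/2}(z_*)$. Apply Lemma \ref{lem:bar} at $z_*$ with radius $s=\frac12\min(\rho,\sigma/(M+K))$, and then Lemma \ref{lem:beur}. We get
\[
M\le Ce/s\le Ce\big(1/\rho+(M+K)/\sigma\big).
\]
For small $e_0$ the term $M$ on the right is absorbed. Multiply by $\rho$ and use \eqref{select}.
\end{proof}

\subsection{Exclusion of crack tips}

\begin{proof}[Proof of Theorem \ref{thm:est}]
Suppose that $q_i(z_0)^2\ge\varepsilon K+n$ along a sequence of solutions indexed by $n$. In \eqref{select} we then have $M\ge\varepsilon K$ and $\rho M\to\infty$. We pass to subsequences freely.

\emph{Step 1: rescaling.} Put
\[
u_n(z):=\sqrt M\,\psi_i(z_*+z/M),\qquad\tilde u_n(z):=\sqrt M\,\psi_j(z_*+z/M).
\]
Discs are now centred at $0$. On the rescaled curve $\Gamma_n$, the speeds $q,\tilde q$ satisfy
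\begin{equation}\label{resc}
\sigma\kappa_i=\tfrac12q^2-\tfrac12\tilde q^2+b_n,\qquad q(0)=1,
\end{equation}
and $q^2\le2$ on discs that exhaust the plane. The functions $b_n$ converge locally in $C^1$ to a constant $b_\infty$, and $\Lambda$ is replaced by $\Lambda M^{-3/2}\to0$.

Lemma \ref{lem:beur} gives $|u_n|\le C\dist(\cdot,\Gamma_n)^{1/2}$ on these discs. By interior estimates, $u_n\to u$ locally uniformly, where $u$ has finite $C^{1/2}$ seminorm on the plane. The limit is harmonic on $\{u\ne0\}$ and has a zero on every circle about $0$. Lemma \ref{lem:bar} and $q(0)=1$ show that $u\not\equiv0$. Caccioppoli's inequality gives
\begin{equation}\label{energy}
\limsup_n\int_{D_R}|\nabla u_n|^2\le CR.
\end{equation}

\emph{Step 2: the other phase disappears.} Apply Theorem \ref{thm:CJK} to fixed multiples of $|\psi_i|$ and $|\psi_j|/\sqrt K$ in $D_{r/4}(z_*)$, where their energies are bounded by Caccioppoli's inequality. After rescaling,
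\[
\int_{D_R}|\nabla u_n|^2\int_{D_R}|\nabla\tilde u_n|^2\le CKR^4/M^2\to0.
\]
For large $R$ the first factor stays away from zero. Since $\tilde u_n$ has a zero on every circle, $\tilde u_n\to0$ in $H^1_{\rm loc}$. By \eqref{kato} and the mean value inequality, the convergence is locally uniform. Lemma \ref{lem:small} now gives $\tilde q\to0$ locally uniformly.

\emph{Step 3: the limit is a crack tip at infinity.} Let $E(R):=\int_{D_R}|\nabla u|^2$. Since $\frac12\Delta u^2=|\nabla u|^2$, Wirtinger's inequality for functions with a zero gives, for almost every $R$,
\begin{equation}\label{bonnet}
E(R)=\int_{\partial D_R}uu_r\le2R\,\|u_{\rm tan}\|_{L^2(\partial D_R)}\|u_r\|_{L^2(\partial D_R)}\le RE'(R).
\end{equation}
So $E(R)/R$ increases to a limit, which is positive and, by \eqref{energy}, finite.

The functions $R^{-1/2}u(R\,\cdot)$ are precompact for locally uniform convergence. Any limit $u_\infty$ as $R\to\infty$ again satisfies \eqref{bonnet}. The identity $\frac12\Delta u^2=|\nabla u|^2$ shows that the energies converge, so equality holds in \eqref{bonnet} for $u_\infty$. The equality cases make $u_\infty$ homogeneous of degree $1/2$ and a first Wirtinger eigenfunction on circles. After a rotation,
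\begin{equation}\label{crack}
u_\infty(re^{i\vartheta})=c\,r^{1/2}\sin(\vartheta/2),\qquad0\le\vartheta\le2\pi,\quad c\ne0.
\end{equation}
Fix $\epsilon\in(0,1)$. It follows that for each large $R$ there is a rotation such that, for large $n$, the parts of $\Gamma_n$ and of phase $j$ in $D_{10R}$ lie within $\epsilon R$ of the positive real axis.

\emph{Step 4: a length bound.} Choose $\chi\in C_c^\infty(D_{10})$ equal to $1$ near $\overline{D_2}\cup([0,5]\times[-1,1])$ and to $0$ for $x\ge6$. Put $\varphi:=\chi\,(|z-5|-2)_+^3$. Its Hessian is at least the identity on $D_2$, and is nonnegative within distance $1$ of the positive real axis.

Let $V(z):=R\nabla\varphi(z/R)$. Let $T$ be the unit tangent of $\Gamma_n$, and $\nu$ the unit normal pointing into phase $j$. Then
\[
|\Gamma_n\cap D_{2R}|\le\int_{\Gamma_n}T\cdot\partial_sV\,ds=-\int_{\Gamma_n}\kappa_i\,V\cdot\nu\,ds.
\]
Insert \eqref{resc}. Rellich's identity gives
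\[
\int_{\Gamma_n}\tfrac12q^2\,V\cdot\nu\,ds=\int\Big(\nabla u_n\cdot DV\,\nabla u_n-\tfrac12|\nabla u_n|^2\dv V\Big)+o(1),
\]
and the corresponding term for $\tilde q$ tends to zero. The term with $b_n$ equals, up to sign, the integral of $\dv(b_nV)$ over phase $j$. Hence, with $C$ independent of $\epsilon$ and $R$,
\begin{equation}\label{length}
\limsup_n|\Gamma_n\cap D_{2R}|\le CR(1+\epsilon|b_\infty|R).
\end{equation}

\emph{Step 5: conclusion.} By the coarea formula there is $R'\in(R,2R)$ such that $\Gamma_n$ meets $\partial D_{R'}$ transversally in at most $|\Gamma_n\cap D_{2R}|/R$ points. Apply \eqref{turn} to each arc of $\Gamma_n\cap D_{R'}$. For large $n$ this gives
\begin{equation}\label{gb}
\Big|\int_{\Gamma_n\cap D_{R'}}\big(\tfrac12q^2+b_\infty\big)ds\Big|\le C(1+\epsilon|b_\infty|R).
\end{equation}
Testing \eqref{kato} with a cutoff yields $\int_{\Gamma_n\cap D_{2R}}q\,ds\le C\sqrt R$. Since $q^2\le2$ and $|\Gamma_n\cap D_{R'}|\ge R$, we obtain
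\[
|b_\infty|R\le C(1+\sqrt R+\epsilon|b_\infty|R).
\]
Taking $\epsilon$ small and then $R$ large shows that $b_\infty=0$.

By \eqref{gb}, the measures $q^2ds$ therefore converge locally weakly to a measure $m$ of finite total mass. From \eqref{kato}, \eqref{length} and the Cauchy--Schwarz inequality,
\[
|\Delta u|(D_R)\le C\sqrt{R_0}+C\sqrt R\;m(\{|z|\ge R_0\})^{1/2}\qquad(R>R_0\gg1).
\]
Thus $|\Delta u|(D_R)=o(\sqrt R)$, and $u_\infty$ is harmonic in the whole plane. This contradicts \eqref{crack}.
\end{proof}

\section{Large capillary-gravity waves in the presence of wind}\label{sec:waves}

From now on integrals and norms are taken over one period, and $\zeta=\xi+i\eta$. We write $L$ for the length of one period of $\Gamma$, and $\delta:=y_{\max}-y_{\min}$ for its height. The mean of $\Im Z_1$ over $\R$ is zero, so $y_{\min}\le0\le y_{\max}$. Unless stated otherwise, constants depend only on $\sigma,G,d,\ell$ and the wind.

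\subsection{Formulation}\label{sec:form}
Let $X$ be the space of $2\pi$-periodic pairs $(\theta,u)$, where $\theta\in C^{1/2}(\R)$ is odd, and $u\in C^1(\R\times[0,\ell])$ is even in $\xi$ and vanishes on the boundary.

Given $\theta$, let $f=\tau-i\theta$ be the periodic holomorphic function in $-d<\eta<0$ that has imaginary part $-\theta$ on $\R$ and is real on $\eta=-d$. We fix its free real constant by requiring that $\sinh f$ have mean zero. Put
\[
Z_2':=ae^{-f},
\]
with $a>0$ chosen so that $Z_2'$ has mean one. Then $e^f$ and $e^{-f}$ both have mean $1/a$. Evaluating on $\eta=-d$ shows that $a\le1$. The stream function in the water is $\psi_2\circ Z_2=\lambda_+\eta$, so $q_2=\lambda_+e^\tau/a$.

Let $\mathcal O\subset X$ be the open set on which $Z_2$ is injective in the closed strip. On $\mathcal O$, the curve $\Gamma=Z_2(\R)$ is embedded, with tangent angle $\theta$. The conformal depth of the region between $\Gamma$ and a lid increases continuously from $0$ to $\infty$ as the lid rises. So exactly one lid gives depth $\ell$, and we translate the picture to put it at $y=\ell$. By the Kellogg--Warschawski theorem, $Z_1$ is locally bounded in $C^{1,1/2}$ and depends continuously on $\theta$ in $C^1$.

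In case (W1) we write $\psi\circ Z_1=\Psi(\eta+u)$, and in case (W2) we write $\psi\circ Z_1=\Psi(\eta)+u$. The equation in the air becomes, respectively,
\begin{equation}\label{ueq}
\Delta u=\frac{U'}U(\eta+u)\big(|Z_1'|^2-|\nabla(\eta+u)|^2\big),\qquad
\Delta u=\gamma(\Psi+u)|Z_1'|^2-\gamma(\Psi).
\end{equation}
Let $\hat u$ solve the zero Dirichlet problem with the relevant right-hand side. Compute $q_1$ from $\hat u$, and set
\[
\hat\theta(\xi):=\frac1\sigma\int_0^\xi\big(\tfrac12q_2^2-\tfrac12q_1^2+Gy-B\big)|Z_2'|\,d\xi,
\]
where $B$ is chosen to make $\hat\theta$ periodic.

The map $\mathcal K(\lambda,\theta,u):=(\hat\theta,\hat u)$ is continuous on $[-1,\infty)\times\mathcal O$ and preserves $2\pi/n$-periodicity. It is locally bounded into $C^1\times W^{2,p}$ for all finite $p$, and so is locally compact. By Schauder theory its fixed points are exactly the waves, and we give the set of waves the topology of $\R\times X$. If $\theta=0$, the maximum principle gives $u=0$. The laminar flows are thus the points $(\lambda,0)$.

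\subsection{Linearized problem}
Define, in cases (W1) and (W2) respectively,
\begin{equation}\label{An}
\begin{aligned}
\mathcal A_n&:=\min_\phi\int_0^\ell U^2(\phi'^2+n^2\phi^2)\,dy,\\
\mathcal A_n&:=U_0\gamma(0)+U_0^2\min_\phi\int_0^\ell\big(\phi'^2+(n^2+\gamma'(\Psi))\phi^2\big)dy,
\end{aligned}
\end{equation}
where $\phi(0)=1$ and $\phi(\ell)=0$. Rescaling $y$ by $n$ shows that $\mathcal A_n/n\to U_0^2$. Hence
\begin{equation}\label{asym}
\lambda_n^2=\sigma n-U_0^2+o(1)\qquad(n\to\infty).
\end{equation}

\begin{lemma}[index]\label{lem:index}
The map $\mathcal K(\lambda,\cdot)$ is differentiable at $0$, locally uniformly in $\lambda$. On $2\pi/n$-periodic pairs, the null space of $I-\mathcal K'(\lambda,0)$ has one basis element, with $\theta=\sin m\xi$, for each multiple $m$ of $n$ such that $\lambda_m=\lambda$. If there is exactly one such $m$, the Leray--Schauder index of $0$ changes at $\lambda_m$.
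\end{lemma}
\begin{proof}
On $\R$ we have $\arg Z_1'=\theta\circ\chi$, where $\chi:=Z_2^{-1}\circ Z_1$ tends to the identity in $C^1$ as $\theta\to0$. By interpolation,
\[
\|\theta\circ\chi-\theta\|_{C^{1/4}}=o(\|\theta\|_{C^{1/2}}).
\]
So $Z_1$ is differentiable at $\theta=0$ with values in $C^1$. The right-hand sides in \eqref{ueq} are then differentiable at $0$ with values in $C^0$. In case (W1) this uses only the continuity of $U'/U$, because the second factor vanishes at $0$. The linear part of $q_1^2$ is H\"older continuous, so composing it with $\chi^{-1}$ causes an error of smaller order.

The $u$-block of $I-\mathcal K'$ corresponds to $\Delta+2(U'/U)\partial_\eta$ or to $\Delta-\gamma'(\Psi)$. It is invertible and independent of $\lambda$. Eliminating $u$ amounts to solving the linearized air problem. For the displacement $\cos mx$, the perturbation of $\psi$ is $-U\phi\cos mx$ or $-U_0\phi\cos mx$, where $\phi$ is the minimizer in \eqref{An}. The perturbations of $\frac12q_1^2$ and $\frac12q_2^2$ are therefore
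\[
\mu^2\mathcal A_m\cos mx\qquad\text{and}\qquad-\lambda_+^2m\coth(md)\cos mx.
\]
So the Schur complement multiplies $\sin m\xi$ by $\mathcal D_m(\lambda)/(\sigma m^2)$. Up to a fixed sign, the index is the product of the signs of these numbers.
\end{proof}

\begin{lemma}[local reduction]\label{lem:loc}
Assume \textup{(W1)} and $\lambda\ge0$. Near the laminar flows, \eqref{wave} is equivalent to a real-analytic equation $\mathcal F(\lambda,h)=0$, where $h$ is the graph function of $\Gamma$ minus its mean. Here $\mathcal F$ maps even mean-zero functions in $C^{2,\alpha}$ to such functions in $C^{0,\alpha}$, and $\mathcal F_h(\lambda,0)\cos mx=\mathcal D_m(\lambda)\cos mx$.
\end{lemma}
\begin{proof}
By Schauder estimates, waves that are close to a laminar flow in $X$ are close to it in $C^{2,\alpha}$. The conformal depths are analytic functions of $h$ and the wall positions, so the implicit function theorem gives the wall positions as analytic functions of $h$. In the air we use Dubreil-Jacotin's change of variables, taking $x$ and $Y:=\Psi^{-1}(\psi)\in[0,\ell]$ as coordinates. Then $y(x,Y)$ satisfies
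\[
(1+y_x^2)y_{YY}-2y_xy_Yy_{xY}+y_Y^2y_{xx}=\frac{U'(Y)}{U(Y)}\,y_Y(1+y_x^2-y_Y^2).
\]
This equation is polynomial in the unknown, and its linearized Dirichlet problem at $y=Y$ is invertible. So $q_1^2$, like $q_2^2$, is analytic in $h$. Let $\mathcal F$ be the mean-zero part of $-\sigma\kappa+\frac12q_2^2-\frac12q_1^2+Gh$. Its linearization was computed in the previous proof.
\end{proof}

\begin{remark}\label{rem:Le}
The same reduction applies in the normalization of \cite{Le}, where the mean depth $d$ is the parameter and the flux $\lambda d$ is fixed. The function $d\mapsto d^{-2}\coth nd$ has negative derivative and range $(0,\infty)$. So every large $n$ has exactly one critical depth, with a transversal crossing, and these depths tend to zero. Restrict to the largest mode having a given critical depth and apply the Crandall--Rabinowitz theorem \cite{CR}. This gives local curves in Le's normalization for every $\sigma>0$.
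\end{remark}

\subsection{Waves of bounded speed}

\begin{lemma}[basic bounds]\label{lem:basic}
There are constants $r_0,c,C>0$, depending only on the wind and the depths, such that for every wave:
\begin{enumerate}[label=\roman*)]
\item $\Gamma$ is at distance at least $2r_0$ from both walls, $c\le Z_2'\le C$ on $\eta=-d$, and $a\ge c$;
\item $|\psi|\le C$;
\item $|B-G\bar y-\lambda_+^2/(2a^2)|\le C$, where $\bar y:=\frac1{2\pi}\int_\Gamma y\,dx\in[y_{\min},y_{\max}]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Reflection across its wall extends $Z_i$ univalently to a strip of twice the width. Its derivative has mean one on the wall. The Koebe distortion and one-quarter theorems give i), since $a^{-2}$ is the mean of $1/Z_2'$.

Extend $w:=(|\psi|-|\Psi(\ell)|)_+$ by zero to the plane. Every point of the air is within $\pi+\ell$ of $\Gamma$. Lemma \ref{lem:beur} with a large radius gives $\sup w\le\frac12\sup w+C$, which proves ii).

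Let $\Pi'=\gamma$ and $\Pi(0)=\frac12U_0^2$. The form
\[
\big(\tfrac12(\psi_y^2-\psi_x^2)-\Pi(\psi)\big)dx-\psi_x\psi_y\,dy
\]
is closed in $\Omega_1$ and restricts to $\frac12(|\nabla\psi|^2-U_0^2)dx$ on $\Gamma$. It is bounded on the lid by i) and ii). Hence $|\int_\Gamma q_1^2dx|\le C$. In the water,
\begin{equation}\label{q2dx}
\int_\Gamma q_2^2\,dx=\lambda_+^2\int\Re\frac1{Z_2'}\,d\xi=\frac{2\pi\lambda_+^2}{a^2}.
\end{equation}
Integrating the interface condition against $dx$ gives iii), because $\kappa\,dx=d\sin\theta$.
\end{proof}

\begin{lemma}[height]\label{lem:height}
Every wave satisfies $\delta\le C\log(2+\lambda_+)$ and, on $\Gamma$,
\[
|Gy-B|\le C(1+\lambda_+^2),\qquad q_1^2\le\varepsilon\lambda_+^2+C_\varepsilon\quad\text{for each }\varepsilon>0.
\]
\end{lemma}
\begin{proof}
Every point of the water above $y_{\min}$ is within $\pi$ of a point of $\Gamma$ at the same height. By Lemma \ref{lem:beur} there is an absolute $T$ such that, for $t\ge y_{\min}$, the supremum of $|\psi_2|$ over $y\ge t+T$ is at most half that over $y\ge t$. Hence $|\psi_2|\le1$ above $y_1:=y_{\min}+C\log(2+\lambda_+)$.

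At points of $\Gamma$ above $y_1+r_0$, apply Theorem \ref{thm:est} to both phases, with $K=|b|+Gr_0+1$ and $\varepsilon=\frac12$. It gives $|\sigma\kappa-b|\le\frac12|b|+C$. If $y_1+r_0\le t\le y_{\max}-1$, some arc of $\Gamma$ of length at least one crosses the slab $t\le y\le t+1$. By \eqref{turn}, $|Gt-B|\le C$. Since $G>0$, these $t$ fill an interval of bounded length. This bounds $\delta$.

The bound on $Gy-B$ now follows from Lemma \ref{lem:basic}. The last bound is Theorem \ref{thm:est} with $i=1$ and $K=C(1+\lambda_+^2)$.
\end{proof}

\begin{prop}[compactness]\label{prop:cpt}
For waves with $\lambda$ in a bounded set, $\kappa$, $L$, $\nabla\psi$ and $\nabla\psi_2$ are uniformly bounded. Every sequence of such waves has a subsequence that converges either to a wave in $\R\times\mathcal O$ or to a self-touching wave.
\end{prop}
\begin{proof}
Lemmas \ref{lem:basic} and \ref{lem:height} and Theorem \ref{thm:est} bound $\delta$, $B$, $q_1$, $q_2$ and $\kappa$. The bed lies above $y_{\min}-d$, since the mean of $\Im Z_2$ over $\R$ exceeds its level by $d$. Lemma \ref{lem:bar}, together with standard estimates away from $\Gamma$, bounds the gradients.

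Being symmetric and embedded, $\Gamma$ meets each of the lines $x=0$ and $x=\pi$ only once. The arc $\Gamma_+$ between them has length
\[
L/2=[z\cdot T]-\int_{\Gamma_+}\kappa\,z\cdot(iT)\,ds.
\]
Insert the interface condition. Rellich's identity and the divergence theorem on $\Omega_i\cap\{0<x<\pi\}$ turn each term into integrals of bounded functions over these regions and their straight sides. So $L$ is bounded.

By the Arzel\`a--Ascoli theorem, along a subsequence the interfaces converge in $C^{1,\beta}$ for all $\beta<1$, and the stream functions converge uniformly. If the limit curve is injective, the maps $Z_i$ converge in $C^{1,\beta}$. By \eqref{ueq}, $(\theta,u)$ then converges in $X$ to a point of $\mathcal O$.
\end{proof}

We also need to compare the air flow with the laminar one.

\begin{lemma}[response of the air]\label{lem:air}
Let $\lambda\ge0$, $L\le L_0$ and $N:=1+\sup|\nabla\psi|$. Then $|\psi|\le C(\delta+|y|)$. Moreover, there is a function $v$ on $\Omega_1$ with the following properties, where $J:=\|\nabla v\|_{L^2(\Gamma)}$.
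\begin{enumerate}[label=\roman*)]
\item $\|q_1^2-U_0^2\|_{L^2(\Gamma)}\le CN(J+\delta)$ and $\|\nabla v\|^2_{L^2(\Omega_1)}\le C(\delta J+N^2\delta^2)$.
\item $J\le CN$. If $|\theta|\le\pi/4$, then $J\le CN^{3/2}\|\sin\theta\|_{L^2(\Gamma)}$.
\item There is a function $H$, zero on the lid, such that $|\nabla H|\le C(|\nabla v|^2+\delta^2)$ in $\Omega_1$ and, along every arc of $\Gamma$,
\[
\int\tfrac12(U_0^2-q_1^2)\,dy=\int dH+O(\delta^2).
\]
\end{enumerate}
The constants depend only on $L_0$, the wind and the depths.
\end{lemma}
\begin{proof}
In case (W1) put $Y:=\Psi^{-1}(\psi)$ and $v:=Y-y$. Then
\[
\Delta v+\frac{U'}U(Y)\big(2v_y+|\nabla v|^2\big)=0,
\]
with $v=-y$ on $\Gamma$ and $v=0$ on the lid. The maximum principle gives $|v|\le\delta$.

In case (W2) put $v:=\psi-\Psi(y)$. Then $\Delta v=c(z)v$, with $c$ bounded and $c>-\beta^2$ for a fixed $\beta\in(0,\pi/\ell)$. For small $\delta$, comparison with $\cos\beta(y-\ell/2)$ gives $|v|\le C\delta$. For other $\delta$ this bound is trivial.

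In both cases $|\psi|\le C(\delta+|y|)$, $|\nabla v|\le CN$ and $|\Delta v|\le CN(|\nabla v|+\delta)$. On $\Gamma$ we have
\[
|\partial_sv|\le C|\sin\theta|,\qquad|q_1^2-U_0^2|\le CN(|\nabla v|+\delta).
\]
Integrating $v\Delta v$ by parts completes the proof of i).

Suppose $|\theta|\le\pi/4$, and put $s_1:=\|\sin\theta\|_{L^2(\Gamma)}$, so that $\delta\le Cs_1$. The field $(0,y-\ell)$ vanishes on the lid and is uniformly transversal to $\Gamma$. Rellich's identity for this field gives
\[
J^2\le C\big(s_1^2+N\|\nabla v\|_{L^2(\Omega_1)}^2+N\delta^2\big)\le C(Ns_1J+N^3s_1^2),
\]
and ii) follows.

For iii), use the closed form
\[
\omega:=\psi_x\psi_y\,dx+\big(\tfrac12(\psi_y^2-\psi_x^2)+\Pi(\psi)\big)dy,
\]
which restricts to $\frac12(U_0^2-q_1^2)dy$ on $\Gamma$. Let $\omega_0:=v_xv_y\,dx+\frac12(v_y^2-v_x^2)dy$, and note that $\Pi(\Psi)=\frac12U^2$. In the two cases we define $H$ by
\begin{align*}
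dH&=\omega-U(Y)^2dY=U(Y)^2\omega_0,\\
dH&=\omega-d(Uv)-U^2dy=\omega_0+O(v^2)\,dy.
\end{align*}
Both forms vanish along the lid. On $\Gamma$, the difference $dH-\omega$ is $0$ in the first case. In the second it is $U'\Psi\,dy$, which has a primitive of size $O(\delta^2)$.
\end{proof}

\subsection{Fast waves}
Throughout this subsection $\lambda$ is large. Put
\[
k:=\frac{\lambda^2}{a\sigma},\qquad R:=B-Gy+\tfrac12q_1^2-\frac{\lambda^2}{2a^2},\qquad\rho:=\frac{2a^2R}{\lambda^2}.
\]
Then $k\asymp\lambda^2$. By the Cauchy--Riemann equations, the interface condition on $\eta=0$ becomes
\begin{equation}\label{sinh}
\tau_\eta=\theta'=k\sinh\tau-\sigma^{-1}R\,|Z_2'|=\tfrac k2\big(e^\tau-(1+\rho)e^{-\tau}\big).
\end{equation}
For $R=0$ this is the classical equation of pure capillary waves. By \eqref{q2dx}, $\int_\Gamma R\,dx=0$. By Lemmas \ref{lem:basic} and \ref{lem:height}, $\sup|\rho|\to0$ as $\lambda\to\infty$, uniformly over all waves.

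\begin{lemma}[speed of the water]\label{lem:tau}
For large $\lambda$, every wave satisfies $|\tau|\le C$.
\end{lemma}
\begin{proof}
By reflection in the bed, the extrema of $\tau$ are attained on $\R$.

\emph{Upper bound.} Suppose that $m:=\max\tau=\tau(\xi_0)\to\infty$ along a sequence with $\lambda\to\infty$. Use the variable $w:=\frac12ke^m(\zeta-\xi_0)$, in which the strips exhaust the lower half-plane. The function $\phi:=e^{f-m}$ satisfies $|\phi|\le1=|\phi(0)|$. Let $F$ and $Z$ be the primitives of $\phi$ and $1/\phi$ that vanish at $-i$. Then $Z$ is univalent. With $\epsilon:=e^{-2m}$, equation \eqref{sinh} gives on $\R$
\begin{equation}\label{blow}
\theta'=|\phi|-\epsilon(1+\rho)|Z'|,\qquad-i(e^{i\theta})'=\overline{F'}-\epsilon(1+\rho)Z'.
\end{equation}

Extend $\log|\phi|+|\Im w|$ evenly across $\R$. Its Laplacian is the measure on $\R$ with density $2(1-\theta')\ge\epsilon|Z'|$. The extension vanishes at $0$ and is at most $|\Im w|$. Jensen's formula therefore bounds $\epsilon\int_{-T}^T|Z'|$ for each $T$. It also shows that a locally uniform subsequential limit of $\phi$ is not identically zero. By Hurwitz's theorem this limit has no zeros, and $Z$ converges to a univalent map.

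By Koebe's theorem, the image of $\R$ under $Z$ is at bounded distance from $0$. Beurling's estimate for the harmonic measure at $-i$ then gives
\[
\big|\{w\in[-T,T]:|Z(w)|>s\}\big|\le C_Ts^{-1/2}.
\]
So $\epsilon Z\to0$ in measure on $[-T,T]$. Integrating \eqref{blow} shows that $\bar F-\epsilon Z+ie^{i\theta}$ is constant on $[-T,T]$ up to $o(1)$. Hence the limit of $F$ has oscillation at most $2$ on $\R$. It is Lipschitz, and so it is bounded by the Phragm\'en--Lindel\"of principle.

We keep the names $F$ and $Z$ for the limits. Thus $Z$ is univalent in the half-plane, and $1/Z'$ has the bounded primitive $F$. We show that this is impossible. Put $p(t):=t\frac d{dt}\log Z'(-it)$. Bieberbach's inequality reads $|p+1|\le2$, which is equivalent to
\[
|p-1|^2\le4(1-\Re p).
\]
In particular $|Z'(-it)|/t$ is nonincreasing. Its limit $c$ is positive, because $|F'(-it)|\le C/t$. Therefore $\int_1^\infty|p-1|^2\,dt/t<\infty$. It follows that $Z'(-ist)/Z'(-it)\to s$ as $t\to\infty$, uniformly for $1\le s\le T$. Hence
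\[
|F(-iTt)-F(-it)|\to c^{-1}\log T,
\]
which contradicts the boundedness of $F$ when $T$ is large.

\emph{Lower bound.} We adapt an argument of Brezis and Merle \cite{BM}. Take any $\xi_0\in\R$ and put $w:=\frac k2(\zeta-\xi_0)$. Let $\tau\le C_0$, and extend
\[
P:=C_0-\tau+e^{C_0}(4-|\Im w|)\ge0
\]
evenly to $D_4(0)$. By \eqref{sinh}, $-\Delta P$ is a measure on $\R$ with density $2\beta$, where
\[
\beta=(1+\rho)e^{-\tau}+e^{C_0}-e^\tau\asymp e^P.
\]
Let $m(r):=\int_{-r}^r\beta$. Green's representation gives $P(r)\ge\frac{m(r)}\pi\log\frac3{2r}$ for $0<r\le1$. So
\begin{equation}\label{ode}
m'(r)\ge c\,\big(3/(2r)\big)^{m(r)/\pi}.
\end{equation}

We claim that $m(r_1)\le m_1:=\pi\big(1-1/\log\frac3{2r_1}\big)$ for a small fixed $r_1$. If not, \eqref{ode} gives $m'\ge c/r$ for $r\ge r_1$, and so $m(Cr_1)\ge2\pi$. Beyond that point $m'\ge cr^{-2}(3/2)^{m/\pi}$. This forces $m$ to blow up before $r=1$ if $r_1$ is small, which proves the claim.

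In $D_{r_1}(0)$ write $P=P_0+P_1$, where $P_1\ge0$ is the Green potential and $P_0\ge0$ is harmonic. Since $\int_{-r_1}^{r_1}e^{P_0}\le C$, Harnack's inequality bounds $P_0$ in $D_{r_1/2}(0)$. Fix $s>1$ with $sm_1<\pi$. Jensen's inequality gives
\[
e^{sP_1(w)}\le\int_{-r_1}^{r_1}\Big(\frac{2r_1}{|w-t|}\Big)^{sm_1/\pi}\frac{\beta(t)\,dt}{m(r_1)}.
\]
So $\beta$ is bounded in $L^s(-r_1/2,r_1/2)$. By H\"older's inequality $P_1(0)\le C$, and hence $\tau(\xi_0)\ge-C$.
\end{proof}

Consequently $|Z_2'|\asymp1$, $L\le C$ and $|\kappa|\le Ck$. We measure the amplitude of a non-laminar wave by
\[
A:=\sup|e^f-1|\in(0,C].
\]
The supremum is attained on $\R$, and $|\tau|$, $|\sin\theta|$ and $\delta$ are at most $CA$. We also introduce a version of the flow force,
\[
\mathcal S(\xi):=1-\cos\theta(\xi)+k\int_0^d\Re\big(\cosh f(\xi-it)-1\big)dt.
\]
The symbol $\lesssim$ will denote inequality up to a factor $C(\log k)^C$.

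\begin{lemma}[decay and flow force]\label{lem:decay}
For $0<t\le d$ and $p=1,2$,
\begin{equation}\label{decay}
|e^{f(\xi-it)}-1|\le\frac Ck\Big(\frac At+\frac{\|R\|_{L^p}}{t^{1/p}}\Big).
\end{equation}
Moreover $\|R\|_{L^2}\lesssim A$ and $\osc\mathcal S\lesssim A^2k^{-1/4}$.
\end{lemma}
\begin{proof}
Multiplying \eqref{sinh} by $\cos\theta$ gives
\[
k\Re\sinh f=(\sin\theta)'+\sigma^{-1}Rx'\qquad\text{on }\R.
\]
A periodic holomorphic function that is real on the bed is recovered at depth $t$ from its real part on $\R$ by a Fourier multiplier of modulus at most $2e^{-|m|t}$. The second term thus contributes at most $C\|R\|_{L^p}t^{-1/p}$. The first contributes at most $CA/t$, by the gradient estimate for the bounded harmonic extension of $\sin\theta$ to the doubled strip. So $|\sinh f|$ obeys \eqref{decay}. Where the right-hand side is small, it is small all the way down to the bed, where $f$ is real. There $f$ is small by continuity, and \eqref{decay} follows. Elsewhere it follows from $A\le C$.

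Now integrate $Z_2'-a$ vertically, using $|e^f-1|\le A$ for $t\le1/k$. We get
\begin{equation}\label{vert}
\delta\le2\sup_\xi|Z_2(\xi)-Z_2(\xi-id)-iad|\le C(A+\|R\|_{L^1})\frac{\log k}k.
\end{equation}

Next we estimate the air. Lemma \ref{lem:air}, and Lemma \ref{lem:beur} with radius comparable to $\delta+1/k$, give
\[
|\psi|\le C(1+k\delta)^{1/2}\big(k^{-1}+\dist(\cdot,\Gamma)\big).
\]
By Lemma \ref{lem:bar} with radius $c/k$ and standard estimates away from $\Gamma$, we obtain $N\le C(1+k\delta)^{1/2}$. Testing \eqref{kato} with a cutoff in $y$ gives $\int_\Gamma q_1\,ds\le C$. Write
\begin{equation}\label{Rform}
R=\tfrac12(q_1^2-U_0^2)-Gy+c_0.
\end{equation}
Since $\int_\Gamma R\,dx=0$, we have $|c_0|\le C(\|q_1^2-U_0^2\|_{L^1}+\delta)$. Hence $\|R\|_{L^1}\le CN$, and \eqref{vert} yields $k\delta\le C(1+k\delta)^{1/2}\log k$. It follows that $N\le C\log k$.

Lemma \ref{lem:air} ii) now gives $J\lesssim A$: use its first bound if $A\ge\frac12$, and its second otherwise. From Lemma \ref{lem:air} i), \eqref{Rform} and \eqref{vert} we obtain in turn
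\begin{equation}\label{rel}
\|q_1^2-U_0^2\|_{L^2}+|c_0|+\|R\|_{L^2}\lesssim A,\qquad\delta\lesssim A/k,\qquad\|\nabla v\|^2_{L^2(\Omega_1)}\lesssim A^2/k.
\end{equation}

Finally, the Cauchy--Riemann equations and \eqref{sinh} give
\[
\mathcal S'=(\theta'-k\sinh\tau)\sin\theta=-\sigma^{-1}Ry'.
\]
By \eqref{Rform}, \eqref{rel} and Lemma \ref{lem:air} iii), the oscillation of $\sigma\mathcal S-H$ along $\Gamma$ is $\lesssim A^2/k$. Also $\|\nabla H\|_{L^1(\Omega_1)}\lesssim A^2/k$. By Fubini's theorem, every interval of length $k^{-1/2}$ therefore contains an abscissa at which $|H|\lesssim A^2k^{-1/2}$ on the vertical segment from the lid down to the first point of $\Gamma$. By the second inequality in \eqref{vert} and Lemma \ref{lem:basic} i), the parameters $\xi$ of these points are $Ck^{-1/2}$-dense in $\R$. On an interval of that length, $\mathcal S$ varies by at most $CA\|R\|_{L^2}k^{-1/4}\lesssim A^2k^{-1/4}$. This proves the last claim.
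\end{proof}

The limiting problem is that of pure capillary waves on deep water. The second part of the next lemma is related to the nonexistence of solitary waves for that problem \cite{IT}.

\begin{lemma}[limit problem]\label{lem:liou}
Let $f=\tau-i\theta$ be holomorphic in the lower half-plane and locally H\"older continuous up to $\R$. Suppose that $\tau$ is bounded, that $\theta'=\sinh\tau$ on $\R$, and that $|e^{f(\xi-it)}-1|\le C/t$. Then $e^f\equiv1$ if either $e^{f(0)}=1$ or
\[
\mathcal S_\infty:=1-\cos\theta(0)+\int_0^\infty\Re\big(\cosh f(-it)-1\big)dt=0.
\]
\end{lemma}
\begin{proof}
Let $\mathscr P$ denote Poisson extension. On $\R$ we have $(\sin\theta)'=\Re\sinh f$ and $(\cos\theta)'=\Im\cosh f$. Bounded harmonic functions are determined by their boundary values. Using also the Cauchy--Riemann equations and the decay, we get
\[
|\nabla\mathscr P[\sin\theta]|=|\sinh f|,\qquad\partial_\eta\mathscr P[\cos\theta]=\Re\cosh f-1.
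\]
If $e^{f(0)}=1$, then $\mathscr P[\cos\theta]$ attains its maximum at $0$ with zero normal derivative. Hopf's lemma gives $\cos\theta\equiv1$.

If $\mathcal S_\infty=0$, then
\begin{equation}\label{tail}
\mathscr P[1-\cos\theta](-it)=-\int_t^\infty\Re\big(\cosh f(-is)-1\big)ds.
\end{equation}
The right-hand side is $O(1/t)$, because $|\cosh f-1|\le C|e^f-1|^2$. As $t\to\infty$, $\pi t$ times the left-hand side increases to $\int_\R(1-\cos\theta)$. Hence $\sin\theta\in L^2(\R)$. This improves the decay of $\sinh f$, and so of $e^f-1$, to $O(t^{-3/2})$. Now \eqref{tail} is $O(t^{-2})$, and so $\cos\theta\equiv1$.

In either case $\sinh f\equiv0$, and the decay gives $e^f\equiv1$.
\end{proof}

\begin{prop}[winding number]\label{prop:wind}
There are $\lambda_*,c,C>0$ and a locally constant function $W$ on $\Sigma_1\cap\{\lambda\ge\lambda_*\}$ such that $c\lambda^2\le W\le C\lambda^2$.
\end{prop}
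\begin{proof}
In the variable $k\zeta$, equation \eqref{sinh} reads $\theta'=\sinh\tau$ up to an error whose $L^2$ norm over a period is at most $Ck^{-1/2}\|R\|_{L^2}=o(A)$. Since $|\tau|\le CA$, local estimates for the Neumann problem give
\begin{equation}\label{holder}
|f(\zeta)-f(\zeta')|\le CA\,(k|\zeta-\zeta'|)^{1/2}\qquad\text{for }k|\zeta-\zeta'|\le1.
\end{equation}

\emph{Step 1: a lower bound.} We claim that for large $\lambda$
\begin{equation}\label{lower}
|e^f-1|\ge cA\qquad\text{on }\R.
\end{equation}
If not, there is a sequence with $\lambda\to\infty$, and there are points $\xi_0,\xi_1$ with $|e^{f(\xi_0)}-1|=o(A)$ and $|e^{f(\xi_1)}-1|=A$. Consider $f(\xi_j+w/k)$ for $j=0,1$, and pass to subsequences using \eqref{holder}. By Lemma \ref{lem:decay},
\[
k\int_{T/k}^d|\cosh f-1|\,dt\le CA^2/T+o(A^2).
\]
So $\mathcal S(\xi_j)/A^2$ passes to the limit. By the same lemma, the two limits are equal.

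Suppose first that $A$ has a positive limit. Both limit functions then satisfy the standing hypotheses of Lemma \ref{lem:liou}. The one at $\xi_0$ has $e^{f(0)}=1$, so it is trivial and its $\mathcal S_\infty$ vanishes. Thus $\mathcal S_\infty=0$ for the limit at $\xi_1$, which is therefore trivial too. This contradicts the choice of $\xi_1$.

Suppose next that $A\to0$. Then $f/A$ converges to bounded holomorphic functions $h_j$ with $|h_j(\xi-it)|\le C/t$. The limiting boundary condition says that the bounded harmonic function $\Im(h_j'+ih_j)$ vanishes on $\R$. By the decay, $h_j=c_je^{-iw}$. Here $c_0=0$ and $|c_1|=1$. But
\[
\frac{\mathcal S(\xi_j)}{A^2}\to\tfrac12(\Im c_j)^2+\tfrac14\Re(c_j^2)=\tfrac14|c_j|^2,
\]
which is again a contradiction. This proves \eqref{lower}.

\emph{Step 2: the size of the winding number.} For a non-laminar wave, let $W$ be the number of clockwise turns of $e^{f(\xi)}-1$ about $0$ in one period. By \eqref{lower} it is locally constant, and \eqref{holder} gives $W\le Ck$.

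Let $I(\eta)$ be the mean of $\log|e^f-1|$ on the horizontal line at height $\eta$. It is convex, and $I'(0^-)=W$ by the argument principle. Choose $T$ large and fixed. For large $\lambda$, \eqref{lower} and \eqref{decay} with $p=2$ give
\[
WT/k\ge I(0)-I(-T/k)\ge\log\frac c{C/T+o(1)}\ge1.
\]

\emph{Step 3: laminar points.} By Lemma \ref{lem:index}, a laminar point of $\Sigma_1$ has the form $(\lambda_m,0)$. By \eqref{asym}, $m$ is unique if $\lambda_*$ is large. Along non-laminar waves tending to this point, $\theta/\|\theta\|_{C^{1/2}}$ approaches the span of $\sin m\xi$. The normalization of $f$ makes its mean $o(\|\theta\|_{C^{1/2}})$. So, along subsequences, $(e^f-1)/\|\theta\|_{C^{1/2}}$ converges uniformly to a nonzero multiple of $\cos m(\zeta+id)$. Hence $W=m$ near $(\lambda_m,0)$, and we give $W$ this value at that point.
\end{proof}

\subsection{Proof of global bifurcation}

\begin{lemma}[water at rest]\label{lem:rest}
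The set $\Sigma_n$ does not meet $\{\lambda=-1\}$. If $\sigma\ge\sigma_0$ or $n\ge n_0$, with $\sigma_0$ and $n_0$ as in Theorem \ref{thm:main}, then $\lambda_n>0$ and $\Sigma_n$ does not meet $\{\lambda=0\}$.
\end{lemma}
\begin{proof}
We have $\kappa\ge0$ at a lowest point of $\Gamma$ and $\kappa\le0$ at a highest point. When $q_2=0$, this gives
\begin{equation}\label{rest}
0\le Gy-B\le\tfrac12\max q_1^2\qquad\text{on }\Gamma.
\end{equation}
At $\lambda=-1$ the interface is therefore flat. Since every $\mathcal D_m(-1)$ is positive, Lemma \ref{lem:index} gives the first claim.

Let $\lambda=0$. For large $\sigma$, Lemma \ref{lem:small} and \eqref{rest} give $\max q_1^2\le C(1+\max q_1^2/\sigma)$. So $|\kappa|\le C/\sigma$, with $C$ independent of $G$ and $\sigma$. For fixed $\sigma$, Proposition \ref{prop:cpt} bounds $\kappa$ independently of $n$. In either regime, a $2\pi/n$-periodic interface that starts horizontally at $x=0$ reaches $x=\pi/n$ with $|\theta|\le\pi/4$. It is thus a graph $y=\bar y+h(x)$ with $|h'|\le1$, and Lemma \ref{lem:bar} bounds $N$.

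Multiply the interface condition by $h$ and integrate in $x$. Lemma \ref{lem:air} and Wirtinger's inequality give
\[
\frac\sigma{\sqrt2}\|h'\|_{L^2}^2\le\frac12\int(q_1^2-U_0^2)h\,dx\le\frac Cn\|h'\|_{L^2}^2.
\]
So $h=0$ when $\sigma n$ is large. Since $\mathcal A_m\le Cm$, we then also have $\mathcal D_m(0)>0$ for all $m\ge n$. Hence $\lambda_n>0$ and $(0,0)\notin\Sigma_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m$ be the largest multiple of $n$ with $\lambda_m=\lambda_n$; it exists by \eqref{asym}. Lemma \ref{lem:index} and Theorem \ref{thm:Rab}, applied to $2\pi/m$-periodic pairs, show that $(\lambda_n,0)\in\Sigma_m\subset\Sigma_n$.

Part a) follows from Lemma \ref{lem:loc} and the Crandall--Rabinowitz theorem \cite{CR}, since the null space is one-dimensional and $\mathcal D_n'(\lambda_n)\ne0$. Part d) follows from Lemma \ref{lem:rest} and connectedness.

For b), take $C$ from Proposition \ref{prop:wind} and put $W_0:=C\max(\lambda_*,\lambda_n)^2$. The set of points of $\Sigma_n$ with $\lambda\ge\lambda_*$ and $W>W_0$ is closed. It is also open, because $\lambda>\lambda_*$ on it. It does not contain $(\lambda_n,0)$, so it is disjoint from $\mathcal C_n$. Thus $\lambda_+^2\le\max(\lambda_*^2,W_0/c)$ on $\mathcal C_n$, and this is $O(n)$ by \eqref{asym}. The remaining bounds come from Proposition \ref{prop:cpt} and Lemma \ref{lem:basic}.

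For c), suppose that no sequence in $\mathcal C_n$ converges to a self-touching wave. By b), Proposition \ref{prop:cpt} and Lemma \ref{lem:rest}, $\mathcal C_n$ is a compact subset of $(-1,\infty)\times\mathcal O$. Now let $m$ be the largest multiple of $n$ with $(\lambda_m,0)\in\mathcal C_n$. Then $\lambda_{jm}\neq\lambda_m$ for $j\ge2$, so the index on $2\pi/m$-periodic pairs changes at $\lambda_m$. The component $\mathcal C_m\subset\mathcal C_n$ is compact. By Theorem \ref{thm:Rab} and Lemma \ref{lem:index}, it contains $(\lambda_{jm},0)$ for some $j\ge2$. This contradicts the choice of $m$.

Finally, a regular $C^1$ curve with $x'\ge0$ is injective. So $x'<0$ somewhere on the limiting interface, and the approximating waves eventually overhang.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take $\gamma=0$. The equation of Lemma \ref{lem:loc} is analytic in $(\lambda,U_0,G,h)$ near
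\[
\lambda=G=0,\qquad U_0^2=\sigma\tanh\ell,\qquad h=0.
\]
At this point $\mathcal D_m=\sigma m(m-\tanh\ell\coth m\ell)$, which vanishes only for $m=1$. Perform a Lyapunov--Schmidt reduction, with $s$ the first Fourier coefficient of $h$. Translation by $\pi$ changes the sign of $s$. So the small non-laminar solutions are given by
\begin{equation}\label{LS}
\sigma+G-U_0^2\coth\ell=\lambda^2\coth d+s^2\,c(s,\lambda,U_0,G)
\end{equation}
for an analytic function $c$.

To find the sign of $c$ at the base point, take $\lambda=G=0$ and reflect the picture vertically. The air then takes the place of the water. Equation \eqref{sinh} holds in a strip of depth $\ell$, with $R=0$ and $U_0^2=a\sigma k\le\sigma k$. On $\R$ we have $\tau=\epsilon\cos\xi+O(\epsilon^2)$, where $\epsilon$ is the first Fourier coefficient of $\tau$ and $|\epsilon|\asymp|s|$. Taking the first Fourier coefficient of $\tau_\eta=k\sinh\tau$ gives
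\[
\epsilon\tanh\ell=k\big(\epsilon+\epsilon^3/8+O(\epsilon^4)\big).
\]
Hence $\sigma-U_0^2\coth\ell\ge\sigma\epsilon^2/8+O(\epsilon^3)$, and $c>0$ near the base point.

Now choose $G>0$ small, and $U_0$ so that the left-hand side of \eqref{LS} is positive and small. Then $\lambda_1>0$. The solutions $(s,\lambda)$ of \eqref{LS} in a fixed neighbourhood of the origin form a compact set inside a much smaller neighbourhood. The component in question cannot leave this set.
\end{proof}

\appendix
\section{Quoted results}

\begin{thm}[Caffarelli, Jerison and Kenig \cite{CJK}]\label{thm:CJK}
Let $w_1,w_2\ge0$ be continuous in the unit disc $D_1$, with $\Delta w_i\ge-1$ and $w_1w_2=0$. There is an absolute constant $C$ such that, for $0<s\le1$,
\[
s^{-4}\int_{D_s}|\nabla w_1|^2\int_{D_s}|\nabla w_2|^2\le C\Big(1+\int_{D_1}|\nabla w_1|^2+\int_{D_1}|\nabla w_2|^2\Big)^2.
\]
\end{thm}

\begin{thm}[Rabinowitz \cite{Rab}; see also \cite{Kie}]\label{thm:Rab}
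Let $I$ be an open interval and $\mathcal O$ an open neighbourhood of $0$ in a Banach space $X$. Let $\mathcal K:I\times\mathcal O\to X$ be continuous and locally compact, with $\mathcal K(\lambda,0)=0$. Let $\Sigma$ be the closure in $I\times\mathcal O$ of the set of nonzero fixed points. Suppose that $(\lambda,0)\notin\Sigma$ for $\lambda\ne\lambda_0$ near $\lambda_0$, and that the Leray--Schauder index of $0$ changes at $\lambda_0$. Then $(\lambda_0,0)\in\Sigma$. If its component in $\Sigma$ is compact, that component contains a point $(\lambda,0)$ with $\lambda\ne\lambda_0$.
\end{thm}

Local compactness suffices here, because the degree argument takes place in an arbitrarily small neighbourhood of the compact component.

\end{document}
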